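\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\title{Splinters of complexity two over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

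\begin{document}

\begin{abstract}
We prove that, over a finite field, splinter surfaces are globally $F$-regular and three-dimensional graded splinters are strongly $F$-regular. Both statements are cases of a theorem on varieties of any dimension with a torus action of complexity at most two.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ is called a splinter if $\cO_X\to f_*\cO_Y$ splits for every finite surjective morphism $f:Y\to X$. In characteristic zero this only says that $X$ is normal, but in characteristic $p>0$ it is a strong condition, closely tied to tight closure theory. Hochster and Huneke \cite{HH94} showed that weakly $F$-regular rings are splinters and that the converse holds for Gorenstein rings. Their work raised the question of whether splinters are $F$-regular in general. Singh \cite{Si} answered it affirmatively for $\Q$-Gorenstein rings, and his theorem extends to rings whose anti-canonical algebra is finitely generated \cite{CEMS}.

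The question has a global counterpart. Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{BMP} extended the splinter condition to pairs, under the name of global $+$-regularity. They conjectured \cite[Conjecture 6.17]{BMP} that a projective splinter $X$ carries a boundary $\Delta$ such that $(X,\Delta)$ is globally $+$-regular and $-(K_X+\Delta)$ is ample. In characteristic $p$ this amounts to saying that $X$ is globally $F$-regular. Krah and Vial \cite{KV} proved that projective splinter surfaces are rational and treated a number of blow-ups of the plane. Rational chain connectedness of globally $+$-regular varieties is studied in \cite{OPTWX}.

Two-dimensional local splinters have rational singularities, so they are $\Q$-Gorenstein and Singh's theorem applies. The only projective splinter curve over an algebraically closed field is $\mathbb{P}^1$. The first cases left open by these results are therefore projective surfaces and three-dimensional rings, beginning with the graded ones. We settle the case of surfaces and the graded case over finite fields, in every characteristic and with no $\Q$-Gorenstein or finite generation hypothesis. More generally, we prove the following.

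\begin{thm}[=Theorems \ref{surface} and \ref{complexity}]\label{main}
Let $k$ be an algebraic extension of $\F_p$, let $X$ be a geometrically integral normal variety over $k$, and let $\Delta$ be an effective $\Q$-divisor on $X$. Assume one of the following.
\begin{enumerate}[$(1)$]
\item $\dim X\le 2$.
\item A torus acts on $X_{\bar k}$, preserving $\Delta_{\bar k}$, and its general orbits have codimension at most two.
\end{enumerate}
Then $(X,\Delta)$ is globally $+$-regular if and only if it is globally $F$-regular.
\end{thm}

Here $X$ need be neither affine nor proper. For affine $X$ we obtain that a three-dimensional graded splinter over a finite field is strongly $F$-regular, and so is a splinter of dimension $d$ graded by a group of rank at least $d-2$ (Corollary \ref{rings}). For projective $X$ we obtain the conjecture of \cite{BMP} for surfaces over finite fields, and for all the varieties in (2) (Corollary \ref{fano}).

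The main step concerns the Zariski decomposition $-(K_X+\Delta)=P+N$ on a surface. Over $\Fbar$ the negative part can be contracted by a theorem of Artin \cite{Ar}, and the positive part is semi-ample by a theorem of Martinelli, Nakamura and Witaszek \cite{MNW}. If $P$ were not big, it would define a fibration with log Calabi--Yau fibers, and a finite cover killing the top cohomology of the generic fiber would not split. Thus $P$ is big. On its ample model, Serre vanishing turns the splittings of finite covers into the required Frobenius splittings.

To pass to higher dimension, we express both properties by inequalities involving only the divisorial valuations of $X$. These inequalities can be transferred to and from the field of torus-invariant functions. That field has a natural model of dimension at most two, which is usually not proper. For this reason we prove (1) for arbitrary surfaces.

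Several of the ingredients have precedents. The Zariski decomposition of the anti-canonical divisor, together with crepant pull-back of Frobenius splittings, was used by Gongyo and Takagi \cite{GT} to study surfaces of globally $F$-regular type. The comparison of Frobenius splittings on a variety and on its torus quotient is due to Watanabe \cite{Wa} for graded rings and to Achinger, Ilten and S\"u\ss{} \cite{AIS} in general. Finiteness of the ground field also plays an essential part in Brenner's theorem \cite{Br} on tight closure and plus closure in two-dimensional graded rings. Our method does not cover threefolds without a torus action, or ground fields that are transcendental over $\F_p$; see Remark \ref{scope}.

For the terminology of birational geometry we refer to \cite{KM}.

\section{Preliminaries}

\subsection{Globally $F$-regular and globally $+$-regular pairs}
Throughout, $k$ is a perfect field of characteristic $p>0$, and $q$ stands for $p^e$. A \emph{variety} is an integral separated scheme of finite type over $k$. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor; we do not require $K_X+\Delta$ to be $\Q$-Cartier. A \emph{finite cover} is a finite surjective morphism from a normal integral scheme. The iterates $F^e$ of the Frobenius morphism of a normal variety are finite covers.

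\begin{defi}[{\cite[Definition 3.1]{SS}, \cite[Section 6]{BMP}}]\label{def}
Let $(X,\Delta)$ be a pair.
\begin{enumerate}[(i)]
\item It is \emph{globally $F$-regular} if, for each effective divisor $D$, the natural map $\cO_X\to F^e_*\cO_X(\lceil (q-1)\Delta\rceil+D)$ splits for some $e\ge 1$.
\item It is \emph{globally $+$-regular} if, for each finite cover $f:Y\to X$, the natural map $\cO_X\to f_*\cO_Y(\lfloor f^*\Delta\rfloor)$ splits.
\end{enumerate}
\end{defi}

When $\Delta=0$, condition (ii) says that $X$ is a splinter. If moreover $X=\Spec R$, condition (i) says that $R$ is strongly $F$-regular. Since $D$ is arbitrary, we may replace $\lceil (q-1)\Delta\rceil$ by $\lfloor q\Delta\rfloor$ in (i).

Let $K$ be the function field of $X$, and let $\cV(X)$ be the set of the valuations $v=\operatorname{ord}_E$ of $K$, where $E$ is a prime divisor on $X$. We write $v(D)$ for the coefficient of $E$ in a $\Q$-divisor $D$, and put
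\[
a(v)=1-v(\Delta).
\]
If $L/K$ is a finite extension and $g\in L$, we denote by $v_L(g)$ the minimum of $v'(g)$, where $v'$ runs through the $\Q$-valued valuations of $L$ extending $v$. For $L=K^{1/q}$ the extension is unique, and we denote it again by $v$.

\begin{lem}\label{valuative}
Let $(X,\Delta)$ be a pair.
\begin{enumerate}[$(1)$]
\item It is globally $+$-regular if and only if, for every finite extension $L/K$, there is a $K$-linear map $\psi:L\to K$ with $\psi(1)=1$ and
\[
v(\psi(g))>v_L(g)-a(v)\qquad (v\in\cV(X),\ g\in L^\times).
\]
\item For an effective divisor $D$, the map $\cO_X\to F^e_*\cO_X(\lfloor q\Delta\rfloor+D)$ splits if and only if there is a $K$-linear map $\phi:K^{1/q}\to K$ with $\phi(1)=1$ and
\[
v(\phi(g))>v(g)-a(v)+\frac{v(D)}{q}\qquad (v\in\cV(X),\ g\in (K^{1/q})^\times).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $b=v(\Delta)$ in (1). In (2), put $L=K^{1/q}$ and $b=v(\Delta)+v(D)/q$. In both cases the target of the map to be split is a subsheaf of the constant sheaf $L$, and its stalk at the codimension one point given by $v$ is $\{g\in L\mid v_L(g)\ge -b\}$. As $X$ is normal, a splitting is the same thing as a $K$-linear map $\psi:L\to K$ with $\psi(1)=1$ that sends each of these stalks into the valuation ring of $v$. Multiplying $g$ by powers of a uniformizer, we see that this means $v(\psi(g))\ge\lfloor v_L(g)+b\rfloor$ for all $g\ne 0$. This is equivalent to $v(\psi(g))>v_L(g)+b-1$.
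\end{proof}

\begin{rem}\label{models}
(1) By Lemma \ref{valuative}, the two properties depend only on $K$, the set $\cV(X)$ and the function $a$, and they persist when $\cV(X)$ is made smaller. In particular they pass from $(X,\Delta)$ to $(X',\pi_*\Delta)$ for a proper birational morphism $\pi:X\to X'$ of normal varieties. Taking $g=1$, we also see that a globally $+$-regular pair has $\lfloor\Delta\rfloor=0$.

(2) By a theorem of Zariski (see \cite[Lemma 2.45]{KM}), a normalized discrete valuation of $K/k$ whose residue field has transcendence degree $\dim X-1$ is \emph{divisorial}, that is, it is given by a prime divisor on a normal projective model of $K$. Suppose that $\cV$ is a set of divisorial valuations that differs from $\cV(X)$ in finitely many elements. Dominating finitely many models, we find a normal projective model $S$ with $\cV\subseteq\cV(S)$. Removing the finitely many superfluous divisors from $S$, we get a normal variety $Y$ with $\cV(Y)=\cV$.
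\end{rem}

\begin{lem}\label{known}
Let $(X,\Delta)$ be a pair.
\begin{enumerate}[$(1)$]
\item $($\cite[Section 6]{BMP}$)$ If it is globally $F$-regular, then it is globally $+$-regular.
\item $($\cite[Theorem 3.9]{SS}$)$ Let $C$ be an effective divisor such that the restriction of the pair to $X\setminus\Supp C$ is globally $F$-regular. If $\cO_X\to F^e_*\cO_X(\lceil (q-1)\Delta\rceil+C)$ splits for some $e\ge 1$, then $(X,\Delta)$ is globally $F$-regular.
\item $($\cite[Theorem 4.3]{SS}$)$ If $X$ is projective and globally $F$-regular, then there is a globally $F$-regular pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample.
\end{enumerate}
\end{lem}

The next lemma is standard. It allows us to work over an algebraically closed field.

\begin{lem}\label{base change}
Let $(X,\Delta)$ be a pair with $X$ geometrically integral.
\begin{enumerate}[$(1)$]
\item If $(X,\Delta)$ is globally $+$-regular, then so is $(X_{\bar k},\Delta_{\bar k})$.
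\item If $(X_{\bar k},\Delta_{\bar k})$ is globally $F$-regular, then so is $(X,\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $k$ is perfect, rounding of divisors commutes with extension of the ground field.

(1) Every finite cover of $X_{\bar k}$ is the base change of a finite cover $f:Y\to X_{k'}$ for some finite Galois extension $k'/k$, so it suffices to find a splitting for $f$. Enlarging $Y$, we may assume that its function field is a normal extension of that of $X$. Let $I\subseteq H^0(X_{k'},\cO_{X_{k'}})$ be the ideal formed by the values at $1$ of all homomorphisms $f_*\cO_Y(\lfloor f^*\Delta_{k'}\rfloor)\to\cO_{X_{k'}}$. Every element of $\operatorname{Gal}(k'/k)$ lifts to an automorphism of $Y$ over $X$, so $I$ is stable under this group.

Let $\psi$ be a splitting for the finite cover $Y\to X$. Choose bases $(b_i)$ and $(b_i^*)$ of $k'/k$ that are dual for the trace form. Then $\psi'(g)=\sum_i b_i^*\psi(b_ig)$ is $k'$-linear, and $\operatorname{tr}_{k'/k}\circ\psi'=\psi$. Hence $\psi'(1)\in I$, and the sum of its Galois conjugates is $1$. Thus $1\in I$.

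(2) Compose a splitting on $X_{\bar k}$ with the map $\cO_X\otimes_k\bar k\to\cO_X$ given by a $k$-linear retraction $\bar k\to k$.
\end{proof}

\subsection{Trace maps, and surfaces over $\Fbar$}
For a finite cover $g:Y'\to Y$ of a normal variety, Grothendieck duality gives a trace map $\Tr_g:g_*\omega_{Y'}\to\omega_Y$. It is generically surjective and compatible with composition. The \emph{parameter test submodule} $\tau(\omega_Y)$ is the smallest nonzero coherent subsheaf $\cN\subseteq\omega_Y$ with $\Tr_F(F_*\cN)\subseteq\cN$; see \cite[Section 2]{BST}.

\begin{thm}\label{covers}
\leavevmode
\begin{enumerate}[$(1)$]
\item $($\cite[Theorem 3.2]{BST}$)$ Every normal variety $Y$ has a finite cover $g:Y'\to Y$ with $\Tr_g(g_*\omega_{Y'})\subseteq\tau(\omega_Y)$.
\item $($\cite{HH92}, \cite[Theorem 1.5]{Bh}$)$ Let $V$ be an integral projective scheme of dimension $d>0$ over any field of characteristic $p$. Then there is a finite cover $V'\to V$ for which $H^d(V,\cO_V)\to H^d(V',\cO_{V'})$ is zero.
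\end{enumerate}
\end{thm}

The hypothesis on the ground field enters through the following facts. They require nothing about the singularities of $S$ or the coefficients of $\Gamma$.

\begin{thm}\label{finite field}
Let $S$ be a normal projective surface over $\Fbar$.
\begin{enumerate}[$(1)$]
\item $($\cite{Ar}, see also \cite[Chapter 14]{Ba}$)$ The surface $S$ is $\Q$-factorial. Every irreducible curve $C\subset S$ with $C^2<0$ is the exceptional locus of a birational morphism onto a normal projective surface.
\item $($\cite[Theorem 1.4]{MNW}$)$ Let $\Gamma$ be an effective $\Q$-divisor and $A$ a nef Cartier divisor on $S$. If $A-(K_S+\Gamma)$ is nef, then $A$ is semi-ample.
\end{enumerate}
\end{thm}

\section{Splittings of varieties with a torus action}

Part (2) of the following proposition is a version with boundary of results in \cite{Wa} and \cite{AIS}.

\begin{prop}\label{torus}
Suppose that $k$ is algebraically closed. Let $(X,\Delta)$ be a pair with $\lfloor\Delta\rfloor=0$. Let a torus $T$ act on $X$, preserving $\Delta$, with general orbits of codimension $c$. Then there is a pair $(Y,\Delta_Y)$ of dimension $c$ with the following properties.
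\begin{enumerate}[$(1)$]
\item If $(X,\Delta)$ is globally $+$-regular, then so is $(Y,\Delta_Y)$.
\item If $(Y,\Delta_Y)$ is globally $F$-regular, then so is $(X,\Delta)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Sumihiro's theorem \cite{Su}, $X$ has a nonempty invariant affine open subset $X^\circ=\Spec A$. Inverting a semi-invariant function, we may assume that $X^\circ$ is smooth and disjoint from $\Supp\Delta$, and that $A$ is generated by semi-invariant units. The weights occurring in $A$ then form a lattice $M$, and
\[
A=A_0[M]=\bigoplus_{u\in M}A_0\chi^u
\]
is a Laurent polynomial ring over the ring of invariants $A_0$. Put $Y^\circ=\Spec A_0$. This is a smooth variety of dimension $c$. If $K_0$ is its function field, the function field of $X$ is $K=K_0(M)$. Since $X^\circ$ is affine, its complement in $X$ is the support of a reduced divisor $C$.

The valuations $w\in\cV(X)$ are of two kinds. Those of the first kind come from the height one primes of $K_0[M]$. They are trivial on $K_0$, and they satisfy $a(w)=1$ and $w(C)=0$. Every other $w$ is given by a component of $C$ or by the inverse image of a prime divisor on $Y^\circ$, so it is $T$-invariant. The homogeneous components of a Laurent polynomial are $k$-linear combinations of its translates under $T$. Hence an invariant $w$ satisfies
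\begin{equation}\label{min}
w\Big(\sum_u g_u\chi^u\Big)=\min_u w(g_u\chi^u)
\end{equation}
on $K_0[M]$. Taking $q$-th powers, we see that \eqref{min} also holds on $K_0^{1/q}[\frac1qM]$.

If $w$ is not trivial on $K_0$, write $w|_{K_0}=\mu_w v$, where $v$ is a normalized discrete valuation and $\mu_w$ is a positive integer. We then say that $w$ \emph{lies over} $v$. The residue field of $w$ has transcendence degree at most $\operatorname{rank}M$ over that of $v$, so $v$ is divisorial. The valuations $v$ obtained in this way are those in $\cV(Y^\circ)$ and finitely many others. By Remark \ref{models} (2), they form the set $\cV(Y)$ for a normal model $Y$ of $K_0$. Only finitely many $w$ lie over each $v\in\cV(Y)$, and we set
\[
a(v)=\min\{a(w)/\mu_w\mid w\text{ lies over }v\}.
\]
We have $0<a(v)\le 1$, and $a(v)=1$ for all but finitely many $v$. Thus $v(\Delta_Y)=1-a(v)$ defines an effective $\Q$-divisor $\Delta_Y$ on $Y$.

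(1) Let $L/K_0$ be a finite extension. Apply Lemma \ref{valuative} (1) to the extension $L(M)/K$ to obtain $\psi:L(M)\to K$. For $g\in L^\times$ and $w$ of the first kind, we have $w_{L(M)}(g)=0$, so $w(\psi(g))\ge 0$. Therefore $\psi(L)\subseteq K_0[M]$. Let $\psi_0(g)\in K_0$ be the constant term of $\psi(g)$. The map $\psi_0:L\to K_0$ is $K_0$-linear and sends $1$ to $1$.

Given $v\in\cV(Y)$, choose $w$ over $v$ with $a(w)=\mu_wa(v)$. Every extension of $w$ to $L(M)$ restricts on $L$ to $\mu_w$ times an extension of $v$. Using \eqref{min}, we get
\[
\mu_wv(\psi_0(g))\ge w(\psi(g))>w_{L(M)}(g)-a(w)\ge\mu_w\big(v_L(g)-a(v)\big)
\]
for $g\in L^\times$. By Lemma \ref{valuative} (1), the pair $(Y,\Delta_Y)$ is globally $+$-regular.

(2) Choose an effective divisor $D$ on $Y$ such that $v(D)\ge 2$ whenever a component of $C$ lies over $v$. Lemma \ref{valuative} (2) provides $q$ and a map $\phi:K_0^{1/q}\to K_0$ for this $D$. We may assume that
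\begin{equation}\label{large}
2/q<a(w)\quad\text{for all }w\in\cV(X).
\end{equation}
Indeed, if $c=0$, any $q$ can be used. If $c>0$, the inequality for $\phi$ at $g=1$ gives $q>v(D)$ for all $v$, so it suffices to enlarge $D$.

Define a $K_0[M]$-linear map
\[
\Phi:K_0^{1/q}[\tfrac1qM]\to K_0[M],\qquad \sum_{u\in\frac1qM}g_u\chi^u\mapsto\sum_{u\in M}\phi(g_u)\chi^u.
\]
It extends to a $K$-linear map $\Phi:K^{1/q}\to K$ with $\Phi(1)=1$. We claim that
\begin{equation}\label{goal}
w(\Phi(x))>w(x)-a(w)+\frac{2w(C)}{q}
\end{equation}
for all $w\in\cV(X)$ and $x\ne 0$. For $w$ of the first kind, this says that $\Phi$ maps the valuation ring of $w$ in $K^{1/q}$ into the one in $K$, which follows by localization.

Now let $w$ be invariant. By $K$-linearity we may assume that $x=\sum g_u\chi^u$ lies in $K_0^{1/q}[\frac1qM]$, and we may also assume that $\Phi(x)\ne 0$. By \eqref{min}, there is $u\in M$ with $\phi(g_u)\ne 0$ and
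\[
w(\Phi(x))-w(x)\ge w(\phi(g_u))-w(g_u).
\]
If $w$ is trivial on $K_0$, the right hand side is zero, and \eqref{goal} follows from \eqref{large}. If $w$ lies over $v$, the right hand side is greater than
\[
-\mu_wa(v)+\frac{\mu_wv(D)}{q}\ge -a(w)+\frac{2w(C)}{q}.
\]
This proves \eqref{goal}.

Thus $\cO_X\to F^e_*\cO_X(\lfloor q\Delta\rfloor+2C)$ splits. Since $\Supp\Delta\subseteq\Supp C$, we have $\lceil (q-1)\Delta\rceil+C\le\lfloor q\Delta\rfloor+2C$. The smooth affine variety $X^\circ$ is globally $F$-regular, so Lemma \ref{known} (2) completes the proof.
\end{proof}

We will also pull Frobenius splittings back along birational morphisms. For projective varieties, the next lemma follows from \cite[Lemma 3.3]{GT}, which extends \cite[Proposition 1.4]{HWY}. The argument given there does not need properness, and we recall it.

\begin{lem}\label{crepant}
Let $(X,\Delta)$ be a pair, and let $\pi:X\to X'$ be a proper birational morphism onto a normal quasi-projective variety. Put $K_{X'}=\pi_*K_X$ and $\Delta'=\pi_*\Delta$. Assume that $K_{X'}+\Delta'$ is $\Q$-Cartier and that $K_X+\Delta\le\pi^*(K_{X'}+\Delta')$. If $(X',\Delta')$ is globally $F$-regular, then so is $(X,\Delta)$.
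\end{lem}

\begin{proof}
Given an effective divisor $D$ on $X$, take an effective Cartier divisor $D'$ on $X'$ with $\pi^*D'\ge D$. Choose a splitting $\phi$ of the map $\cO_{X'}\to F^e_*\cO_{X'}(\lceil (q-1)\Delta'\rceil+D')$. By duality, $\phi$ corresponds to a rational function $s$ with
\[
\operatorname{div}_{X'}(s)\ge (q-1)(K_{X'}+\Delta')+D'.
\]
Pulling back and rounding up gives $\operatorname{div}_X(s)\ge (q-1)K_X+\lceil (q-1)\Delta\rceil+D$. So the same map $\phi:K^{1/q}\to K$ splits $\cO_X\to F^e_*\cO_X(\lceil (q-1)\Delta\rceil+D)$.
\end{proof}

\section{Zariski decomposition and finite covers}

We first translate splittings into sections of adjoint sheaves. Let $(X,\Delta)$ be a pair such that $r(K_X+\Delta)$ is Cartier for some $r\ge 1$. Adjoining $r$-th roots of finitely many local equations of this divisor, we get a finite cover $f:Y\to X$ for which $f^*(K_X+\Delta)$ is Cartier. For any such cover, $f^*\Delta$ has integer coefficients, and we put
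\[
\cM=\cO_Y(-f^*(K_X+\Delta)).
\]
If $g:Y'\to Y$ is a finite cover and $G$ is an effective Cartier divisor on $Y'$, duality gives
\begin{equation}\label{duality}
\Hom\big((fg)_*\cO_{Y'}((fg)^*\Delta+G),\cO_X\big)\cong H^0(Y',\omega_{Y'}(-G)\otimes g^*\cM).
\end{equation}
Restricting a homomorphism to $f_*\cO_Y(f^*\Delta)$ corresponds to applying the trace $\Tr_g$, twisted by $\cM$. For $Y'=Y$ and $G=0$, evaluation at $1$ defines a map
\[
\varepsilon:H^0(Y,\omega_Y\otimes\cM)\to H^0(X,\cO_X).
\]
Thus a section $s$ in the right hand side of \eqref{duality} is a splitting exactly when $\varepsilon(\Tr_g(s))=1$.

The next two statements are known to experts (compare \cite[Section 6]{BMP} and \cite{KV}). We prove them in the relative form that we need.

\begin{lem}\label{no CY}
Let $(X,\Delta)$ be a pair with $K_X+\Delta$ $\Q$-Cartier, and let $X\to Z$ be a projective surjective morphism onto a variety of smaller dimension. If $K_X+\Delta$ is $\Q$-linearly trivial on the generic fiber, then $(X,\Delta)$ is not globally $+$-regular.
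\end{lem}

\begin{proof}
Adjoining a root of one more function, we can choose $f:Y\to X$ so that $\cM$ is trivial on the generic fiber $V$ of $Y\to Z$. Put $d=\dim V>0$, and take $V'\to V$ as in Theorem \ref{covers} (2). Let $g:Y'\to Y$ be the normalization of $Y$ in the function field of $V'$, so that $V'$ is the generic fiber of $Y'\to Z$.

The trace $H^0(V',\omega_{V'})\to H^0(V,\omega_V)$ is dual to $H^d(V,\cO_V)\to H^d(V',\cO_{V'})$, and therefore it vanishes. Since $\omega_Y\otimes\cM$ is torsion-free, $\Tr_g$ vanishes on $H^0(Y',\omega_{Y'}\otimes g^*\cM)$. Hence the finite cover $fg$ admits no splitting.
\end{proof}

\begin{lem}\label{ample}
Let $(X,\Delta)$ be a globally $+$-regular pair, with $X$ projective over an affine variety. If $-(K_X+\Delta)$ is an ample $\Q$-Cartier divisor, then $(X,\Delta)$ is globally $F$-regular.
\end{lem}

\begin{proof}
Take $f:Y\to X$ as above, so that $\cM$ is ample, and write $\tau=\tau(\omega_Y)$. Given an effective divisor $D$ on $X$, choose an effective Cartier divisor $G\ge f^*D$ on $Y$. For $i\ge 0$ put
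\[
\cN_i=\Tr_{F^i}\big(F^i_*(\tau(-G))\big)\subseteq\tau.
\]
The minimality of $\tau$ gives $\Tr_F(F_*\tau)=\tau$. It follows that
\[
\cN_1\supseteq\Tr_F\big(F_*(\tau(-pG))\big)=\tau(-G)=\cN_0.
\]
Since $\cN_{i+1}=\Tr_F(F_*\cN_i)$, the sheaves $\cN_i$ form an ascending chain. Its stable member is nonzero and is preserved by $\Tr_F$, so it equals $\tau$. Fix $i$ such that $F^i_*(\tau(-G))\to\tau$ is surjective. By Serre vanishing, there is $j\ge 1$ such that
\begin{equation}\label{serre}
H^0\big(Y,\tau(-G)\otimes\cM^{p^{i+j}}\big)\to H^0\big(Y,\tau\otimes\cM^{p^j}\big)
\end{equation}
is surjective.

Let $g:Y'\to Y$ be as in Theorem \ref{covers} (1). The finite cover $f\circ F^j\circ g$ has a splitting, and its trace under $g$ is a section $s\in H^0(Y,\tau\otimes\cM^{p^j})$ with $\varepsilon(\Tr_{F^j}(s))=1$. Lift $s$ along \eqref{serre}. By \eqref{duality}, with $e=i+j$, the lift is a splitting of
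\[
\cO_X\to f_*F^e_*\cO_Y(qf^*\Delta+G).
\]
This map factors through $F^e_*\cO_X(\lfloor q\Delta\rfloor+D)$, which proves the lemma.
\end{proof}

We now turn to surfaces. The following proposition says that the positive part of the anti-log canonical divisor comes from an ample divisor on a birational model. It is the central step of the proof.

\begin{prop}\label{zariski}
Let $(X,\Delta)$ be a two-dimensional globally $+$-regular pair over $\Fbar$, with $X$ projective over an affine variety. Then there is a projective birational morphism $\pi:X\to X'$ onto a normal surface, again projective over an affine variety, such that $-(K_{X'}+\Delta')$ is ample for $\Delta'=\pi_*\Delta$, and
\[
-(K_X+\Delta)=-\pi^*(K_{X'}+\Delta')+N
\]
with $N$ effective and $\pi$-exceptional.
\end{prop}

\begin{proof}
Put $Z=\Spec H^0(X,\cO_X)$. The morphism $X\to Z$ is projective and surjective, with connected fibers. Embed $X$ as an open subset of a normal projective surface $S$. By Theorem \ref{finite field} (1), all surfaces in this proof are $\Q$-factorial. By a complete curve we mean an irreducible curve that is proper over $\Fbar$. The complete curves on $X$ are exactly the curves in the fibers of $X\to Z$.

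Suppose that $X$ contains a complete curve $C$ with $C^2<0$ and $(K_X+\Delta)\cdot C\ge 0$. Contract $C$ on $S$, and let $\pi_1:X\to X_1$ be the induced morphism onto the image of $X$. The surface $X_1$ is quasi-projective and proper over $Z$, hence projective over $Z$. Moreover
\[
\pi_1^*(K_{X_1}+\pi_{1*}\Delta)=K_X+\Delta+bC,\qquad b=-\frac{(K_X+\Delta)\cdot C}{C^2}\ge 0.
\]
Each such contraction lowers the Picard number of $S$. After finitely many of them, we obtain $\pi:X\to X'$ and $N\ge 0$ satisfying the formula in the statement, such that the divisor $P=-(K_{X'}+\Delta')$ has the following property:
\begin{equation}\tag{$\star$}
P\cdot C>0\quad\text{for every complete curve $C\subset X'$ with $C^2<0$.}
\end{equation}
By Remark \ref{models} (1), the pair $(X',\Delta')$ is globally $+$-regular. It remains to prove that $P$ is ample.

\begin{cl}\label{nef}
For every $q$, the divisor $(1-q)K_{X'}-\lfloor q\Delta'\rfloor$ is linearly equivalent to an effective divisor. Moreover, $P\cdot C\ge 0$ for every complete curve $C\subset X'$.
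\end{cl}

\begin{proof}[Proof of Claim \ref{nef}]
A splitting for the finite cover $F^e$ is a nonzero element of
\[
\Hom\big(F^e_*\cO_{X'}(\lfloor q\Delta'\rfloor),\cO_{X'}\big)\cong H^0\big(X',(1-q)K_{X'}-\lfloor q\Delta'\rfloor\big),
\]
which gives the first assertion. For the second, we may assume by $(\star)$ that $C^2\ge 0$. Then every effective divisor has nonnegative degree on $C$, so $((1-q)K_{X'}-\lfloor q\Delta'\rfloor)\cdot C\ge 0$. Divide by $q$ and let $q$ tend to infinity.
\end{proof}

Suppose first that $\dim Z=2$. Then $X'\to Z$ is birational, so every complete curve has negative self-intersection. By $(\star)$, the divisor $P$ is ample over $Z$. As $Z$ is affine, $P$ is ample.

Next suppose that $\dim Z=1$. Again it is enough to show that $P\cdot C>0$ for every complete curve $C$. If this fails for $C$, then $P\cdot C=0$ and $C^2\ge 0$, by Claim \ref{nef} and $(\star)$. Since the fibers are connected, $C$ is then the support of a whole fiber. Thus $P$ has degree zero on the generic fiber $V$, which is a regular projective curve.
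\begin{itemize}
\item If $\Delta'|_V\ne 0$, then $\deg K_V<0$ and $H^1(V,\cO_V)=0$. By Riemann--Roch, every divisor of degree zero on $V$ is principal.
\item If $\Delta'|_V=0$, then $(1-p)K_V$ has degree zero, and it has a nonzero section by Claim \ref{nef}. Hence it is principal.
\end{itemize}
In both cases $P|_V\sim_\Q 0$, contrary to Lemma \ref{no CY}.

Finally, suppose that $Z$ is a point. Then $X'$ is projective and $P$ is nef. Choose $r\ge 1$ such that $rP$ is Cartier. The divisor $rP-(K_{X'}+\Delta')=(r+1)P$ is nef, so $P$ is semi-ample by Theorem \ref{finite field} (2). By Lemma \ref{no CY}, the morphism with connected fibers defined by $P$ is birational. A curve contracted by it would have $C^2<0$ and $P\cdot C=0$, which $(\star)$ excludes. Therefore $P$ is ample.
\end{proof}

To apply the proposition to an arbitrary surface, we change the surface in codimension two.

\begin{lem}\label{semiproper}
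Let $X$ be a normal surface over $\Fbar$, and assume that $H^0(X,-mK_X)\ne 0$ for some $m\ge 1$. Then there is a normal model $X'$ of its function field which is projective over an affine variety and satisfies $\cV(X')=\cV(X)$.
\end{lem}

\begin{proof}
Take a normal projective model $S$ with $\cV(X)\subseteq\cV(S)$. Let $B$ be the sum of the finitely many prime divisors on $S$ whose valuations are not in $\cV(X)$. We choose $S$ so that $B$ has as few components as possible. If $B=0$, take $X'=S$. Otherwise, Theorem \ref{finite field} (1) shows that no component of $B$ has negative self-intersection, so $B$ is nef.

By assumption, $K_S+\Gamma_0\sim_\Q B_0$ for an effective $\Q$-divisor $\Gamma_0$ and a $\Q$-divisor $B_0$ supported on $B$. Choose $n\ge 1$ such that $nB$ is Cartier and $nB\ge B_0$. Then $\Gamma=\Gamma_0+nB-B_0$ is effective, and
\[
nB-(K_S+\Gamma)\sim_\Q 0.
\]
Theorem \ref{finite field} (2) shows that $B$ is semi-ample. Some positive multiple of $B$ is therefore the pull-back of a hyperplane under a morphism $S\to\mathbb{P}^l$. The surface $X'=S\setminus B$ is projective over $\mathbb{A}^l$, and $\cV(X')=\cV(X)$.
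\end{proof}

\section{Main results}

In this section, $k$ is an algebraic extension of $\F_p$. We begin with surfaces.

\begin{thm}\label{surface}
Let $(X,\Delta)$ be a pair over $k$, with $X$ geometrically integral of dimension at most two. Then $(X,\Delta)$ is globally $+$-regular if and only if it is globally $F$-regular.
\end{thm}

\begin{proof}
By Lemma \ref{known} (1), we only need to show that a globally $+$-regular pair is globally $F$-regular. By Lemma \ref{base change}, we may assume that $k=\Fbar$.

If $X$ is a point, there is nothing to prove. If $X$ is an affine curve, Lemma \ref{ample} applies directly. Let $X$ be a projective curve. The splittings of $F^e$ give $\deg(K_X+\Delta)\le 0$, as in the proof of Claim \ref{nef}. Divisor classes of degree zero on $X$ are torsion, so Lemma \ref{no CY} excludes equality. Hence Lemma \ref{ample} applies again.

Now let $X$ be a surface. A splitting of the Frobenius morphism gives $H^0(X,(1-p)K_X)\ne 0$. By Lemma \ref{semiproper} and Remark \ref{models} (1), we may therefore assume that $X$ is projective over an affine variety. Let $\pi:X\to X'$ be as in Proposition \ref{zariski}. The pair $(X',\Delta')$ is globally $+$-regular and $-(K_{X'}+\Delta')$ is ample, so it is globally $F$-regular by Lemma \ref{ample}. Since
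\[
K_X+\Delta=\pi^*(K_{X'}+\Delta')-N\le\pi^*(K_{X'}+\Delta'),
\]
Lemma \ref{crepant} shows that $(X,\Delta)$ is globally $F$-regular.
\end{proof}

We deduce the statement in arbitrary dimension.

\begin{thm}\label{complexity}
Let $(X,\Delta)$ be a pair over $k$, with $X$ geometrically integral. Suppose that a torus acts on $X_{\bar k}$, preserving $\Delta_{\bar k}$, with general orbits of codimension at most two. Then $(X,\Delta)$ is globally $+$-regular if and only if it is globally $F$-regular.
\end{thm}

\begin{proof}
As before, we may assume that $k=\Fbar$ and that $(X,\Delta)$ is globally $+$-regular. In particular $\lfloor\Delta\rfloor=0$. The pair $(Y,\Delta_Y)$ of Proposition \ref{torus} has dimension at most two, and it is globally $+$-regular by part (1) of that proposition. It is globally $F$-regular by Theorem \ref{surface}. Part (2) of the proposition now shows that $(X,\Delta)$ is globally $F$-regular.
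\end{proof}

\begin{cor}\label{rings}
Let $R$ be a finitely generated $\Z^r$-graded $k$-algebra which is a domain. Assume that the degrees of its nonzero homogeneous elements generate a group of rank at least $\dim R-2$. Then the following are equivalent.
\begin{enumerate}[$(1)$]
\item $R$ is a splinter.
\item $R$ is weakly $F$-regular.
\item $R$ is strongly $F$-regular.
\end{enumerate}
In particular, they are equivalent for every three-dimensional finitely generated graded domain $R=\bigoplus_{n\ge 0}R_n$ with $R_0=k$.
\end{cor}

\begin{proof}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are due to Hochster and Huneke \cite{HH89}, \cite{HH94}. Suppose that $R$ is a splinter. Then $R$ is normal, so it contains the algebraic closure $k'$ of $k$ in its field of fractions. The nonzero elements of $k'$ are roots of unity. Since units of a $\Z^r$-graded domain are homogeneous, it follows that $k'\subseteq R_0$.

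Replacing $k$ by $k'$, we may assume that $\Spec R$ is geometrically integral. The grading defines a torus action, and the dimension of its general orbits is the rank of the group generated by the degrees. Hence Theorem \ref{complexity} applies with $\Delta=0$ and gives (3).
\end{proof}

\begin{cor}\label{fano}
Let $X$ be a geometrically integral projective splinter over $k$. Assume that $\dim X\le 2$, or more generally that a torus acts on $X_{\bar k}$ with general orbits of codimension at most two. Then there is an effective $\Q$-divisor $\Gamma$ such that $-(K_X+\Gamma)$ is ample and $(X,\Gamma)$ is globally $F$-regular, hence globally $+$-regular. Thus \cite[Conjecture 6.17]{BMP} holds for $X$.
\end{cor}

\begin{proof}
Combine Theorem \ref{complexity} with Lemma \ref{known} (3) and (1).
\end{proof}

Reduction from characteristic zero produces varieties over finite fields, so Theorem \ref{surface} also has a consequence in characteristic zero. Recall that a normal projective variety is of \emph{Fano type} if it carries a klt boundary whose anti-log canonical divisor is ample.

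\begin{cor}
Let $S$ be a normal complex projective surface, and let $S_A$ be a model of $S$ over a finitely generated subring $A\subset\mathbb{C}$. Then $S$ is of Fano type if and only if the fiber $S_\mu$ is a splinter for all closed points $\mu$ in a dense open subset of $\Spec A$.
\end{cor}

\begin{proof}
For a general closed point $\mu$, the fiber $S_\mu$ is a geometrically integral normal surface over a finite field. By Theorem \ref{surface}, the condition on the fibers therefore says that $S$ is of globally $F$-regular type. This is equivalent to being of Fano type by \cite[Theorem 5.1]{GT}.
\end{proof}

\begin{rem}\label{scope}
Proposition \ref{torus} and Lemmas \ref{crepant}, \ref{no CY} and \ref{ample} hold over every algebraically closed field of characteristic $p$. Theorem \ref{finite field} does not. Over an uncountable field, the blow-up of $\mathbb{P}^2$ at nine very general points has a nef anti-canonical divisor that is not semi-ample, because the normal bundle of the strict transform of the cubic through the points has infinite order. The proof of Proposition \ref{zariski} breaks down for this surface, and we make no claim over such fields. Nor do we decide whether a three-dimensional splinter over a finite field is strongly $F$-regular in the absence of a torus action.
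\end{rem}

\begin{thebibliography}{OPTWX}

\bibitem[AIS]{AIS}
P.~Achinger, N.~Ilten and H.~S\"u\ss, \emph{$F$-split and $F$-regular varieties with a diagonalizable group action}, J. Algebraic Geom. \textbf{26} (2017), 603--654.

\bibitem[Ar]{Ar}
M.~Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. \textbf{84} (1962), 485--496.

\bibitem[Ba]{Ba}
L.~B\u{a}descu, \emph{Algebraic surfaces}, Universitext, Springer, 2001.

\bibitem[Bh]{Bh}
B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012), 1757--1786.

\bibitem[BMP+]{BMP}
B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{138} (2023), 69--227.

\bibitem[BST]{BST}
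M.~Blickle, K.~Schwede and K.~Tucker, \emph{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015), 61--109.

\bibitem[Br]{Br}
H.~Brenner, \emph{Tight closure and plus closure in dimension two}, Amer. J. Math. \textbf{128} (2006), 531--539.

\bibitem[CEMS]{CEMS}
A.~Chiecchio, F.~Enescu, L.~E.~Miller and K.~Schwede, \emph{Test ideals in rings with finitely generated anti-canonical algebras}, J. Inst. Math. Jussieu \textbf{17} (2018), 171--206.

\bibitem[GT]{GT}
Y.~Gongyo and S.~Takagi, \emph{Surfaces of globally $F$-regular and $F$-split type}, Math. Ann. \textbf{364} (2016), 841--855.

\bibitem[HWY]{HWY}
N.~Hara, K.-i.~Watanabe and K.-i.~Yoshida, \emph{Rees algebras of $F$-regular type}, J. Algebra \textbf{247} (2002), 191--218.

\bibitem[HH1]{HH89}
M.~Hochster and C.~Huneke, \emph{Tight closure and strong $F$-regularity}, M\'em. Soc. Math. France (N.S.) \textbf{38} (1989), 119--133.

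\bibitem[HH2]{HH92}
M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. (2) \textbf{135} (1992), 53--89.

\bibitem[HH3]{HH94}
M.~Hochster and C.~Huneke, \emph{Tight closure of parameter ideals and splitting in module-finite extensions}, J. Algebraic Geom. \textbf{3} (1994), 599--670.

\bibitem[KM]{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics \textbf{134}, Cambridge University Press, 1998.

\bibitem[KV]{KV}
J.~Krah and C.~Vial, \emph{On proper splinters in positive characteristic}, preprint, 2023.

\bibitem[MNW]{MNW}
D.~Martinelli, Y.~Nakamura and J.~Witaszek, \emph{On the basepoint-free theorem for log canonical threefolds over the algebraic closure of a finite field}, Algebra Number Theory \textbf{9} (2015), 725--747.

\bibitem[OPTWX]{OPTWX}
E.~A.~\"Ozavc{\i}, Zs.~Patakfalvi, K.~Tucker, J.~Waldron and Z.~Xu, \emph{On rational chain connectedness of globally $+$-regular varieties}, arXiv:2602.16945.

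\bibitem[SS]{SS}
K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010), 863--894.

\bibitem[Si]{Si}
A.~K.~Singh, \emph{$\Q$-Gorenstein splinter rings of characteristic $p$ are $F$-regular}, Math. Proc. Cambridge Philos. Soc. \textbf{127} (1999), 201--205.

\bibitem[Su]{Su}
H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974), 1--28.

\bibitem[Wa]{Wa}
K.-i.~Watanabe, \emph{$F$-regular and $F$-pure normal graded rings}, J. Pure Appl. Algebra \textbf{71} (1991), 341--350.

\end{thebibliography}

\end{document}
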